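\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\dA}{\,d\mathcal H^2}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Rayleigh and Taylor limits for drops of arbitrary shape]{The Rayleigh and Taylor limits for conducting drops of arbitrary shape: An approach via the Dirac operator}
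\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conducting liquid drop breaks up when its charge or the applied electric field is too large. The classical explanations, due to Rayleigh and Taylor, concern spheres and spheroids and do not exclude that some other shape remains stable. We prove that no smooth shape does. If a drop of volume $V$ in $\R^3$, with charge $Q$ and in a uniform field $E$, is in equilibrium with nonnegative second variation, then $Q^2\le CV$, $|E|^2\le CV^{-1/3}$, and its area is at most $CV^{2/3}$. The constant $C$ is absolute, and nothing is assumed on the symmetry, the topology, the curvature or the area of the drop. The proof rests on families of four deformations, indexed by the quaternion units, along which the second variations of the Coulomb energy add up to zero. This turns stability into a purely geometric inequality for the Dirac operator of the surface.

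\medskip
\noindent\textbf{MSC classes}: 49Q10, 35R35, 76B45, 53C27.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main result}

\subsection{State-of-the-art}

This paper is concerned with the amount of electric stress that surface tension can sustain in a conducting drop. In 1882 Rayleigh \cite{Ray} found that a spherical drop of volume $V$ and charge $Q$ is linearly unstable when $Q^2>48\pi V$, in units where the surface tension and the permittivity equal one. A neutral drop in a uniform field $E$ elongates and finally bursts \cite{WT}. By approximating its shape with a spheroid, Taylor \cite{Tay} located the loss of stability at $|E|^2R\approx 0.2$, where $R$ is the radius of the undeformed drop. These two thresholds, the \emph{Rayleigh limit} and the \emph{Taylor limit}, are commonly read as bounds on what any drop can bear.

The calculations, however, only concern particular shapes. Fontelos-Friedman \cite{FF} proved that infinitely many branches of nonspherical charged equilibria bifurcate from the sphere. Axisymmetric branches were followed numerically by Miksis \cite{Mik} and Basaran-Scriven \cite{BS1,BS2}, and ellipsoidal shapes were studied with the virial method by Rosenkilde \cite{Ros}. These works leave open whether a long, flat, branched or perforated drop could be stable at a much larger charge or field. To the best of our knowledge it was not known, in either problem, whether there is any finite limit which is valid for all shapes.

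The variational theory does not answer this question. Goldman-Novaga-Ruffini \cite{GNR} and Muratov-Novaga \cite{MN} showed that for every nonzero charge the energy has no minimizer, and that even the ball can be improved by perturbations which are small in the Hausdorff distance. In a uniform field the energy is unbounded from below, also among convex sets, by Goldman-Ruffini \cite{GR}. Hence energy comparison of this kind sees no threshold at all. The relevant notion is the one used by Rayleigh, namely the sign of the second variation.

Without electric forces, the stable equilibria are the balls by Barbosa-do Carmo \cite{BdC}. In Gamow's model, where the charge is spread uniformly over the volume, the nonexistence of large minimizers is known \cite{KM,FKN}, and Chodosh-Gianocca \cite{CG} have recently determined the sharp threshold. These arguments use global minimality. For stable critical sets of that model with weak repulsion we refer to Julin \cite{Jul}. A conductor presents a different difficulty. Its charge density is not bounded a priori, and the electric pressure can balance an arbitrarily large curvature, as it does on Taylor's cone \cite{Tay}. The problem is therefore not a lower order perturbation of the constant mean curvature problem, and the regularity theory of the latter is not available.

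\subsection{Statement of the Main Theorem}

By a \emph{drop} we mean a bounded connected open set $\Omega\subset\R^3$ with smooth boundary $\Sigma$. We write $V=|\Omega|$ and $P=\mathcal H^2(\Sigma)$. The Coulomb energy of a signed measure $\mu$ is
\[
I(\mu)=\frac1{8\pi}\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|}.
\]
Given a charge $Q\in\R$ and a field $E\in\R^3$, the energy of the drop is
\begin{equation}\label{eq:energy}
J(\Omega)=\mathcal H^2(\pa\Omega)+\min\Big\{I(\mu)-\int E\cdot x\,d\mu \,:\, \operatorname{supp}\mu\subset\overline\Omega,\ \mu(\overline\Omega)=Q\Big\},
\end{equation}
where the minimum is over signed measures of finite energy. Rayleigh's problem is the case $E=0$ and Taylor's problem is the case $Q=0$.

We call $\Omega$ a \emph{stable equilibrium} if
\begin{equation}\label{eq:stable}
\liminf_{t\to0}\frac{J(\Phi_t(\Omega))-J(\Omega)}{t^2}\ge0
\end{equation}
for every smooth family of diffeomorphisms $\Phi_t$ of $\R^3$ with $\Phi_0=\mathrm{id}$ and $|\Phi_t(\Omega)|=V$. In other words, at fixed volume the first variation vanishes and the second is nonnegative. Such a drop satisfies the Young-Laplace equation
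\begin{equation}\label{eq:YL}
H=\lambda+\tfrac12 g^2\qquad\text{on }\Sigma.
\end{equation}
Here $H$ is the sum of the principal curvatures, positive for the ball, $g$ is the surface density of the optimal measure in \eqref{eq:energy}, and the constant $\lambda$ is the pressure of the liquid relative to its surroundings.

\begin{mtheorem}
There is an absolute constant $C$ such that, for all $Q\in\R$ and $E\in\R^3$, every stable equilibrium of \eqref{eq:energy} satisfies
\[
Q^2\le C\,V,\qquad |E|^2\le C\,V^{-1/3}\qquad\text{and}\qquad P\le C\,V^{2/3}.
\]
Moreover, its boundary is connected and mean convex, and $0\le\lambda\le CV^{-1/3}$. If $\lambda=0$, then $E=0$, the drop is a ball and $Q^2=48\pi V$.
\end{mtheorem}

Some comments are in order. The first two inequalities say that a Rayleigh limit and a Taylor limit exist for drops of arbitrary shape, with the classical dependence on the volume. Beyond these limits every equilibrium is unstable, and in particular $J$ has no smooth local minimizer in any $C^k$ topology. The third is a reverse isoperimetric inequality, which excludes thin sheets, long threads and fine networks at every charge and field. Smoothness is used only qualitatively, and $C$ does not depend on the genus.

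We do not obtain the sharp constants. The proof uses no compactness argument, so $C$ could be computed, but its value would be large. It is natural to expect that for $E=0$ the ball is the only stable equilibrium, so that the best constant in the first inequality is $48\pi$. This remains open.

\subsection{Overview of the proof and the structure of the paper}

If the charges are carried along with a deformation instead of being redistributed, the energy can only increase. We may thus test stability with frozen charges, for which the second variation of $I$ is a double integral of the Hessian of $|x-y|^{-1}$. Given a quaternion valued function $q$ on $\Sigma$, consider the four vector fields $\im(qe_\alpha)$, where $e_0,\dots,e_3$ are the quaternion units. For every pair of points, the sum of the Hessians over these four fields is a multiple of the Laplacian of $|x-y|^{-1}$, which is zero. The electrostatic energy disappears and we are left with
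\begin{equation}\label{eq:intro}
\int_\Sigma|\nabla q|^2\dA\le\int_\Sigma\big(2|\D q|^2-2\lambda\, q\cdot\D q\big)\dA\qquad\text{whenever }\int_\Sigma\nu q\dA=0,
\end{equation}
where $\D$ is the extrinsic Dirac operator of $\Sigma$. The cancellation is the one behind Earnshaw's theorem, and summing second variations over a family of fields is a classical device, see Lawson-Simons \cite{LS}. The point here is that the family depends on an arbitrary function.

The rest of the argument is geometric. From \eqref{eq:intro} and $H\ge\lambda$ we deduce that there is a set $Z$ of at most $9^3$ points such that
\begin{equation}\label{eq:intro2}
\int_\Sigma\dist(x,Z)^2\dA\le C\,V^{4/3}.
\end{equation}
Virial identities then bound the charge, the field and the area.

In \textbf{Section 2} we introduce the Dirac operator and collect the inequalities that we need. The only deep one is due to Hijazi-Montiel \cite{HM}. In \textbf{Section 3} we prove \eqref{eq:intro} and show that $\lambda\ge0$. In \textbf{Section 4} we bound the left side of \eqref{eq:intro2} by $CV/\lambda$. This bound degenerates for small $\lambda$, which is the regime of the ball at the Rayleigh limit. In \textbf{Section 5} we show that in this regime the drop is nearly round. \textbf{Section 6} combines these results.

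\section{Notation and preliminary results}

The letters $c$ and $C$ denote positive absolute constants. The outer unit normal of $\Sigma$ is $\nu$, and $\tau_1,\tau_2$ is a local orthonormal tangent frame with $\tau_1\times\tau_2=\nu$. We write $\pa_1,\pa_2$ for the derivatives along $\tau_1,\tau_2$. For functions on $\Sigma$, the symbols $\nabla$ and $\Delta$ stand for the tangential gradient and the Laplace-Beltrami operator. The norm and the real scalar product of $L^2(\Sigma)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$.

\subsection{The Dirac operator}

We identify $\R^3$ with the imaginary part of the quaternions $\HH$, so that $vw=-v\cdot w+v\times w$ for $v,w\in\R^3$. We set $e_0=1$ and let $e_1,e_2,e_3$ be any positively oriented orthonormal basis of $\R^3$. The scalar product of $\HH$ is $p\cdot q=\re(\bar pq)$. Left or right multiplication by $b$ has as its adjoint the multiplication by $\bar b$ on the same side.

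For $q:\Sigma\to\HH$ we define
\[
q_\pm=\tau_1\pa_1q\pm\tau_2\pa_2q,\qquad \D q=\tau_1\pa_2q-\tau_2\pa_1q=-\nu q_+ .
\]
This is the operator of quaternionic surface theory, see \cite{KPP}. Equivalently, $\D q\dA=dx\wedge dq$, so $\D q$ and $q_+$ do not depend on the frame. A rotation of the frame by the angle $\theta$ multiplies $q_-$ on the left by $e^{2\theta\nu}$, so that $p_-\cdot q_-$ and $p_-\cdot(\nu q_-)$ are well defined too.

The operator $\D$ is elliptic, and it is symmetric by Stokes' theorem applied to $\bar p\,dx\,q$. Hence $L^2(\Sigma;\HH)$ has an orthonormal basis of smooth eigenfunctions of $\D$, and the spectrum is discrete. For constant $b\in\HH$ and real valued $f$ we have
\begin{equation}\label{eq:basic}
\D(qb)=(\D q)b,\qquad \D x=2\nu,\qquad \D f=\nabla f\times\nu .
\end{equation}
The parallelogram law gives
\begin{equation}\label{eq:para}
|\D q|^2+|q_-|^2=2|\nabla q|^2 .
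\end{equation}
Since $\nu q_-=\tau_2\pa_1q+\tau_1\pa_2q$, we have
\[
p_+\cdot\D q+p_-\cdot(\nu q_-)=2(\pa_1p\cdot\pa_2q-\pa_2p\cdot\pa_1q).
\]
The right side is a sum of Jacobians and integrates to zero. Thus
\begin{equation}\label{eq:null}
\la p_+,\D q\ra=-\la p_-,\nu q_-\ra .
\end{equation}
Finally, if $q$ is defined on $\R^3$, then
\begin{equation}\label{eq:ambient}
\D q=-\nu\sum_{j=1}^3e_j\frac{\pa q}{\pa x_j}-\pa_\nu q .
\end{equation}

\subsection{Function spaces}

Suppose that $\Sigma$ is connected. Let $0=\Lambda_0<\Lambda_1\le\dots$ be the eigenvalues of $-\Delta$, with real orthonormal eigenfunctions $f_k$. For $\psi=\sum\psi_kf_k$ with $\psi_k\in\HH$ we set
\[
[\psi]^2=\sum_{k}\frac{\Lambda_k}{1+\Lambda_k}|\psi_k|^2=\min_{\xi\in H^1(\Sigma;\HH)}\big(\|\psi-\xi\|^2+\|\nabla\xi\|^2\big).
\]
This is a Hilbert seminorm, and the second expression shows that
\begin{equation}\label{eq:lip}
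[G(\psi)]\le\operatorname{Lip}(G)\,[\psi]
\end{equation}
for every Lipschitz map $G$. If $\psi$ has mean zero, we set
\[
\|\psi\|_{-1}=\Big(\sum_{k\ge1}\Lambda_k^{-1}|\psi_k|^2\Big)^{1/2}=\sup\{\la\psi,q\ra:\|\nabla q\|\le1\}.
\]

\subsection{Functional and geometric inequalities}

We use the following result of Hijazi-Montiel \cite{HM}.

\begin{theorem}\label{thm:HM}
Let $\Omega$ be a drop with $H>0$. Then every smooth $q:\Sigma\to\HH$ satisfies
\begin{equation}\label{eq:HM}
\la q,\D q\ra\le\int_\Sigma\frac{|\D q|^2}{H}\dA .
\end{equation}
\end{theorem}

Let us explain how this is read from \cite{HM}. There it is proved that on the mean convex boundary of a compact spin manifold with nonnegative scalar curvature, every spinor field satisfies
\[
\int H^{-1}|\mathbf D\varphi|^2\ge\frac14\int H|\varphi|^2,\qquad
\mathbf D=\frac H2-\gamma(N)\sum_a\gamma(\tau_a)\nabla_{\tau_a}.
\]
Here $N$ is the inner normal, $\gamma$ is the Clifford multiplication, $\nabla$ is the ambient spin connection, and we have converted to our normalization of $H$. For a domain in $\R^3$ the spinor fields are $\HH$-valued functions and $\gamma$ is left multiplication. Hence $\mathbf D=\frac H2-\D$, and \eqref{eq:HM} follows by expanding the square.

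For real Lipschitz functions on $\Sigma$ we write
\[
T(u,v,w)=\int_\Sigma u\,dv\wedge dw .
\]
This form is alternating by Stokes' theorem. We need Wente's inequality \cite{Wen} with a constant which does not depend on the surface. This is known, see Topping \cite{Top}, and we include the short proof.

\begin{lemma}\label{lem:wente}
It holds $|T(u,v,w)|\le C\|\nabla u\|\,\|\nabla v\|\,\|\nabla w\|$.
\end{lemma}

\begin{proof}
We may assume that the functions are smooth and that the three norms equal one. Then the map $F=(u,v,w):\Sigma\to\R^3$ has area at most $\frac12\|\nabla F\|^2=\frac32$. Its winding number $n$ is an integer valued function on $\R^3$ with compact support, whose total variation is at most this area, and $T(u,v,w)=\int n\,dy$. By the Sobolev inequality in $BV$ we have $\int|n|\le\int|n|^{3/2}\le C$.
\end{proof}

The last lemma is elementary. Distances to subspaces are measured in $L^2(\Sigma)$.

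\begin{lemma}\label{lem:tent}
Let $u:\Sigma\to\R$ be continuous, let $\Y\subset L^2(\Sigma)$ be a subspace of dimension at most $N$, and let $A>0$ and $L\in(0,\infty]$. Assume that $\dist(G(u),\Y)\le A$ for every $1$-Lipschitz $G:\R\to\R$ with $|G|\le L$. Then there is a nonempty set $Z\subset\R$ of at most $N+1$ points such that
\[
\int_\Sigma\min\{\dist(u,Z),L\}^2\dA\le4(N+1)A^2 .
\]
\end{lemma}

\begin{proof}
For $s<t\le\infty$ let $G_{s,t}=\min\{\dist(\cdot,\R\setminus(s,t)),L\}$. The norm $\|G_{s,t}(u)\|$ is continuous and nondecreasing in $t$, and tends to zero as $t\to s$. Starting from $t_0=\min u$, choose finite $t_1<t_2<\dots$ with $\|G_{t_{i-1},t_i}(u)\|=2A$ for as long as this is possible.

Suppose that $N+1$ steps can be made. Then some combination $G=\sum_{i=1}^{N+1} c_iG_{t_{i-1},t_i}$ with $\max|c_i|=1$ has $G(u)\perp\Y$. The intervals are disjoint, so $G$ is $1$-Lipschitz, $|G|\le L$ and $\|G(u)\|\ge2A$. This contradicts the assumption. Hence the process stops at some $t_n$ with $n\le N$, and then $\|G_{t_n,\infty}(u)\|\le2A$. The set $Z=\{t_0,\dots,t_n\}$ has the required property.
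\end{proof}

\section{The stability inequality}

\subsection{Variations with frozen charges}

Let $\Omega$ be a stable equilibrium. We recall some classical potential theory, see \cite{Lan} and \cite[Section 1]{GR}. The optimal measure in \eqref{eq:energy} is $\mu=g\dA$ with $g\in C^\infty(\Sigma)$. If
\[
U(x)=\int\frac{d\mu(y)}{4\pi|x-y|},
\]
then $U-E\cdot x$ is constant on $\overline\Omega$, and $2I(\mu)$ is the Dirichlet integral of $U$ over $\R^3$. When $E=0$, the density $g$ does not change sign. From now on $I=I(\mu)$.

For a diffeomorphism $\Phi$ we set
\[
F(\Phi)=\mathcal H^2(\Phi(\Sigma))+I(\Phi_\#\mu)-\int E\cdot\Phi\,d\mu,\qquad W(\Phi)=|\Phi(\Omega)| .
\]
For $X\in C_c^\infty(\R^3;\R^3)$ we denote by $F'[X]$, $F''[X]$, $W'[X]$, $W''[X]$ the derivatives at $t=0$ along $\mathrm{id}+tX$. We may differentiate under the integral sign, because $g$ is bounded and the differentiated Coulomb kernels are $O(|x-y|^{-1})$.

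The vector area element of the deformed surface is $\nu+tn_X+t^2\,\pa_1X\times\pa_2X$, where
\[
n_X=\sum_{a=1}^2\big((\tau_a\cdot\pa_aX)\nu-(\nu\cdot\pa_aX)\tau_a\big).
\]
With $\delta X=X(x)-X(y)$ and $\omega=(x-y)/|x-y|$ we therefore have
\begin{equation}\label{eq:second}
\begin{split}
F''[X]&=\int_\Sigma\Big(\sum_a(\nu\cdot\pa_aX)^2+2\nu\cdot(\pa_1X\times\pa_2X)\Big)\dA
+\iint\frac{3(\omega\cdot\delta X)^2-|\delta X|^2}{8\pi|x-y|^3}\,d\mu\,d\mu,\\
W''[X]&=\int_\Sigma X\cdot n_X\dA .
\end{split}
\end{equation}

\begin{lemma}\label{lem:var}
There is $\lambda\in\R$ such that \eqref{eq:YL} holds and, for every $C^1$ vector field $X$,
\begin{equation}\label{eq:first}
\int_\Sigma\Div_\Sigma X\dA-\iint\frac{\delta X\cdot(x-y)}{8\pi|x-y|^3}\,d\mu\,d\mu-\int E\cdot X\,d\mu=\lambda\int_\Omega\Div X\,dx .
\end{equation}
Moreover, $F''[X]\ge\lambda W''[X]$ for every smooth $X$ with $\int_\Sigma X\cdot\nu\dA=0$.
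\end{lemma}

\begin{proof}
Only the values of $X$ on $\overline\Omega$ matter, so we may assume that it has compact support. Fix $X_*$ with $W'[X_*]=1$ and set $\lambda=F'[X_*]$. Let $W'[X]=0$. By the implicit function theorem there is a smooth function $s(t)$ with $s(0)=s'(0)=0$ and $s''(0)=-W''[X]$ such that $\Phi_t=\mathrm{id}+tX+s(t)X_*$ preserves the volume of $\Omega$.

The measure $(\Phi_t)_\#\mu$ is a competitor in \eqref{eq:energy}, so $F(\Phi_t)\ge J(\Phi_t(\Omega))$, with equality at $t=0$. Hence \eqref{eq:stable} gives $F'[X]=0$ and $F''[X]-\lambda W''[X]\ge0$. By linearity $F'=\lambda W'$. This is \eqref{eq:first}, which extends to $C^1$ fields by approximation.

By the jump relations, the gradient of $U-E\cdot x$ has the boundary values $0$ from inside and $-g\nu$ from outside, so its principal value on $\Sigma$ is $-\frac12g\nu$. The two electric terms in \eqref{eq:first} thus add up to $-\frac12\int_\Sigma g^2X\cdot\nu\dA$, and \eqref{eq:YL} follows.
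\end{proof}

\subsection{Cancellation of the Coulomb term}

We define
\[
\A=\Big\{q\in C^\infty(\Sigma;\HH):\int_\Sigma\nu q\dA=0\Big\}
\]
and the symmetric bilinear form
\[
S(p,q)=2\la\D p,\D q\ra-\la\nabla p,\nabla q\ra-2\lambda\la p,\D q\ra .
\]
Note that $S(p,qb)=S(p\bar b,q)$ for $b\in\HH$.

\begin{proposition}\label{prop:key}
If $\Omega$ is a stable equilibrium, then $S(q,q)\ge0$ for all $q\in\A$.
\end{proposition}

\begin{proof}
Extend $q$ to a function in $C_c^\infty(\R^3;\HH)$ and let $X_\alpha=\im(qe_\alpha)$ for $\alpha=0,\dots,3$. For $v\in\R^3$ and $a\in\HH$ we have $v\cdot\im(ae_\alpha)=(\bar av)\cdot e_\alpha$, and $\bar av$ is the conjugate of $-va$. It follows that $\int_\Sigma X_\alpha\cdot\nu\dA=0$ for each $\alpha$, and that
\begin{equation}\label{eq:sum}
\sum_\alpha\big(v\cdot\im(ae_\alpha)\big)\big(w\cdot\im(be_\alpha)\big)=(va)\cdot(wb)\qquad\text{for }v,w\in\R^3,\ a,b\in\HH .
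\end{equation}
We apply \eqref{eq:sum} to each term of \eqref{eq:second}. First,
\[
\sum_\alpha(\omega\cdot\delta X_\alpha)^2=|q(x)-q(y)|^2,\qquad\sum_\alpha|\delta X_\alpha|^2=3|q(x)-q(y)|^2,
\]
so the four double integrals add up to zero. Next, $\sum_\alpha(\nu\cdot\pa_aX_\alpha)^2=|\pa_aq|^2$. For orthogonal $v,w\in\R^3$ we have $(va)\cdot(wb)=-(wa)\cdot(vb)$. Hence the identity
\[
\nu\cdot(\pa_1X\times\pa_2X)=(\tau_1\cdot\pa_1X)(\tau_2\cdot\pa_2X)-(\tau_2\cdot\pa_1X)(\tau_1\cdot\pa_2X)
\]
yields
\[
\sum_\alpha\nu\cdot(\pa_1X_\alpha\times\pa_2X_\alpha)=2(\tau_1\pa_1q)\cdot(\tau_2\pa_2q)=|\D q|^2-|\nabla q|^2 .
\]
In the same way,
\[
\sum_\alpha X_\alpha\cdot n_{X_\alpha}=\sum_a\big((\nu q)\cdot(\tau_a\pa_aq)-(\tau_aq)\cdot(\nu\pa_aq)\big)=2(\nu q)\cdot q_+=2\,q\cdot\D q .
\]
Altogether $\sum_\alpha(F''[X_\alpha]-\lambda W''[X_\alpha])=S(q,q)$, and Lemma \ref{lem:var} gives the claim.
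\end{proof}

\subsection{Admissible pairs}

Until Section 6 we use only the following two properties of a stable equilibrium.

\begin{definition}
A drop $\Omega$ and a number $\lambda\in\R$ form an \emph{admissible pair} if $H\ge\lambda$ on $\Sigma$ and $S(q,q)\ge0$ for all $q\in\A$.
\end{definition}

If $(\Omega,\lambda)$ is admissible, then so is $(r\Omega,\lambda/r)$ for every $r>0$. An important role is played by the three linear functions
\[
\ell_i=3x_i+xe_i=2x_i+x\times e_i,\qquad i=1,2,3.
\]
They satisfy $\sum_i\ell_ie_i=0$.

\begin{lemma}\label{lem:linear}
The functions $\ell_i$ belong to $\A$, and for every smooth real function $u$
\begin{equation}\label{eq:linear}
\sum_{i=1}^3S(\ell_i,\ell_i)=36\lambda V,\qquad S(\ell_i,u)=4\lambda\int_\Sigma\nu_iu\dA .
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum_je_j\,\pa\ell_i/\pa x_j=3e_i-3e_i=0$. The divergence theorem gives $\ell_i\in\A$, and \eqref{eq:ambient} gives
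\[
\D\ell_i=-\pa_\nu\ell_i=-2\nu_i+e_i\times\nu,\qquad|\D\ell_i|^2=1+3\nu_i^2 .
\]
The full gradient of $\ell_i$ in $\R^3$ has squared norm $6$. Therefore $|\nabla\ell_i|^2=6-|\D\ell_i|^2$ and, by Green's formula, $\la\ell_i,\D\ell_i\ra=-6V$. Thus
\[
S(\ell_i,\ell_i)=\int_\Sigma(9\nu_i^2-3)\dA+12\lambda V,
\]
and the first identity follows. For the second, \eqref{eq:basic} gives $2\D\ell_i\cdot\D u=2e_i\cdot\nabla u=\nabla\ell_i\cdot\nabla u$, while $u\cdot\D\ell_i=-2\nu_iu$.
\end{proof}

We denote by $\HH+x\HH$ the space of functions $a+xb$ on $\Sigma$ with $a,b\in\HH$.

\begin{lemma}\label{lem:solve}
Let $(\Omega,\lambda)$ be admissible. Then $\lambda\ge0$ and $\Sigma$ is connected. For every smooth $\phi$ orthogonal to $\HH+x\HH$ there is $q\in\A$ with $\D q=\phi$.
\end{lemma}

\begin{proof}
By \eqref{eq:linear} we have $\lambda\ge0$, and hence $H\ge0$. If $\Sigma$ were disconnected, then $\R^3\setminus\overline\Omega$ would have a bounded component. At a point of its closure farthest from the origin we would have $H<0$, which is impossible.

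By \eqref{eq:basic}, $\la\D q,xb\ra=2\la q,\nu b\ra=-2b\cdot\int_\Sigma\nu q\dA$. Thus $q\in\A$ if and only if $\D q\perp x\HH$. In particular, if $\D q=0$, then $q\in\A$ and $0\le S(q,q)=-\|\nabla q\|^2$. So the kernel of $\D$ consists of the constants, and the last claim follows from the Fredholm alternative.
\end{proof}

\section{Estimates for positive pressure}

By a \emph{grid} we mean a set $Z=Z_1\times Z_2\times Z_3\subset\R^3$, in some orthonormal coordinates, where each $Z_j\subset\R$ is nonempty and has at most nine points. We then write $d_j=\dist(\cdot,Z_j)$, so that $\dist(x,Z)^2=\sum_jd_j(x_j)^2$. The aim of this section is the following estimate.

\begin{proposition}\label{prop:grid}
If $(\Omega,\lambda)$ is admissible and $\lambda>0$, then there is a grid $Z$ such that
\[
\int_\Sigma\dist(x,Z)^2\dA\le\frac{CV}{\lambda}.
\]
\end{proposition}

The statement is scale invariant, so \emph{in the rest of this section we assume that $\lambda=1$}. Then $H\ge1$, and Theorem \ref{thm:HM} together with \eqref{eq:para} gives
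\begin{equation}\label{eq:gap}
\la q,\D q\ra\le\|\D q\|^2\le2\|\nabla q\|^2
\end{equation}
for all $q$. In particular, $\D$ has no eigenvalue in $(0,1)$.

Since $\sum_\alpha\bar e_\alpha ve_\alpha=0$ for $v\in\R^3$, the definition of $\D$ shows that $\sum_\alpha\la e_\alpha q,\D(e_\alpha q)\ra=0$. Applying \eqref{eq:gap} to $e_1q$, $e_2q$ and $e_3q$ we get $-\la q,\D q\ra\le6\|\nabla q\|^2$. As $\D$ is symmetric, it follows that
\begin{equation}\label{eq:form}
|\la p,\D q\ra|\le6\|\nabla p\|\,\|\nabla q\|\qquad\text{and}\qquad S(q,q)\le15\|\nabla q\|^2
\end{equation}
for all $p$ and $q$.

We first show that the Laplacian has only a few small eigenvalues. The test function is obtained by a reflection in the spectrum of $\D$. This preserves the right side of \eqref{eq:intro}, but increases the left side for a slowly varying function.

\begin{lemma}\label{lem:eigen}
It holds $\Lambda_5\ge32^{-2}$.
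\end{lemma}

\begin{proof}
For $f$ in the real span of $f_1,\dots,f_5$, let $p$ be the projection of $f$ onto the eigenspaces of $\D$ with eigenvalues of modulus at least $\frac14$, and let $q=f-2p$. The condition $q\in\A$ consists of four real linear equations, so it can be met by some $f$ with $\|\nabla f\|=1$. By \eqref{eq:basic}, $\|\D f\|=1$ and $\la f,\D f\ra=0$. The map $f\mapsto q$ only changes the signs of some coefficients in an eigenbasis of $\D$. Hence $\|\D q\|=1$ and $\la q,\D q\ra=0$, and $S(q,q)\ge0$ reads as $\|\nabla q\|^2\le2$.

Let $m_k$ be the eigenvalues of $\D$ and $a_k$ the coefficients of $f$. Since $\sum m_ka_k^2=0$ and no $m_k$ lies in $(0,1)$, we have
\[
\|\D(f-p)\|^2\le\frac14\sum_{m_k<0}|m_k|a_k^2=\frac14\sum_{m_k\ge1}m_ka_k^2\le\frac14 .
\]
Thus $2\|\nabla p\|^2\ge\|\D p\|^2\ge\frac34$. Moreover, $\|p\|\le4$ and $\|\Delta f\|\le\sqrt{\Lambda_5}$. We conclude that
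\[
2\ge\|\nabla q\|^2=1+4\la\Delta f,p\ra+4\|\nabla p\|^2\ge\frac52-16\sqrt{\Lambda_5}. \qedhere
\]
\end{proof}

The next lemma is a dual form of the stability inequality.

\begin{lemma}\label{lem:dual}
Every smooth $\psi:\Sigma\to\HH$ satisfies
\[
\frac12\min_{b\in\HH}\,[\psi-xb]\le\|\D\psi\|_{-1}\le8\,[\psi].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:para} and \eqref{eq:form} we have, for all $\xi$ and $q$,
\[
\la\D\psi,q\ra=\la\psi-\xi,\D q\ra+\la\xi,\D q\ra\le\big(\sqrt2\,\|\psi-\xi\|+6\|\nabla\xi\|\big)\|\nabla q\|.
\]
This gives the second inequality.

For the first, let $\eta=\psi-xb$ with the optimal $b$ and set $\phi=\eta-(1-\Delta)^{-1}\eta$. Then $\la\phi,\cdot\ra$ is the scalar product with $\eta$ associated with $[\,\cdot\,]$. Hence $\phi$ is orthogonal to $\HH+x\HH$, and
\[
\la\phi,\psi\ra=[\eta]^2=\|\phi\|^2+\|\phi\|_{-1}^2 .
\]
By Lemma \ref{lem:solve} there is $q\in\A$ with $\D q=\phi$. The inequality $S(q,q)\ge0$ gives $\|\nabla q\|^2\le2\|\phi\|^2+2\|\phi\|_{-1}\|\nabla q\|$, and so $\|\nabla q\|\le2[\eta]$ by Young's inequality. Finally,
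\[
[\eta]^2=\la q,\D\psi\ra\le2[\eta]\,\|\D\psi\|_{-1}. \qedhere
\]
\end{proof}

The volume now enters through Lemma \ref{lem:linear}.

\begin{lemma}\label{lem:two}
In suitable orthonormal coordinates, $[x_1]+[x_2]\le C\sqrt V$.
\end{lemma}

\begin{proof}
\textbf{Step 1: One component of the normal is weakly small.}
The functions $\nu_1,\nu_2,\nu_3$ have mean zero, and they are linearly independent because the Gauss map is onto. So the matrix $M_{ij}=\la\nu_i,(-\Delta)^{-1}\nu_j\ra$ is positive definite. Let $\gamma^2$ be its least eigenvalue and $e$ a corresponding unit eigenvector, so that $\|\nu\cdot e\|_{-1}=\gamma$. We claim that
\begin{equation}\label{eq:gamma}
\gamma^2\le CV .
\end{equation}
The real functions $u_i=\sum_j(M^{-1})_{ij}(-\Delta)^{-1}\nu_j$ satisfy
\[
\int_\Sigma\nu u_i\dA=e_i,\qquad\|\nabla u_i\|^2=(M^{-1})_{ii}\le\gamma^{-2}.
\]
Let $u=\sum_ju_je_j$ and $p_i=3u_i+ue_i$. Since $\int_\Sigma\nu u\dA=-3$, we have $p_i\in\A$. By \eqref{eq:linear} and $\sum_i\ell_i\bar e_i=0$,
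\[
\sum_iS(\ell_i,p_i)=3\sum_iS(\ell_i,u_i)+S\Big(\sum_i\ell_i\bar e_i,u\Big)=36 .
\]
The form $S$ is nonnegative on $\A$. The Cauchy-Schwarz inequality, \eqref{eq:linear} and \eqref{eq:form} therefore give $36^2\le36V\cdot C\gamma^{-2}$, which is \eqref{eq:gamma}.

\medskip
\noindent\textbf{Step 2: From the normal to the coordinates.}
Choose the axes so that $x_1,x_2,x_3$ are orthogonal with respect to $[\,\cdot\,]$ and $[x_1]\le[x_2]\le[x_3]$. The reflection $\psi=x-2(x\cdot e)e$ satisfies $\D\psi=2(\nu\cdot e)e$ by \eqref{eq:ambient}. Lemma \ref{lem:dual} provides $b\in\HH$ with $[\psi-xb]\le4\gamma$.

If $|b|\le\frac12$, then $|\psi(x)-xb|\ge\frac12|x|$ on $\R^3$. This linear map thus has a $2$-Lipschitz left inverse, and \eqref{eq:lip} gives $[x]\le8\gamma$.

If $|b|>\frac12$, we write $2\nu b=\D\psi-\D(\psi-xb)$ and obtain $\|\nu\|_{-1}\le C\gamma$ from Lemma \ref{lem:dual}. Since $\D x_2=e_2\times\nu$, the same lemma provides $a\in\HH$ with $[x_2-xa]\le C\gamma$. On the other hand,
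\[
[x_2-xa]^2=[x_1]^2|a|^2+[x_2]^2|1-e_2a|^2+[x_3]^2|a|^2\ge\tfrac12[x_2]^2 .
\]
In both cases $[x_1]\le[x_2]\le C\gamma$, and we conclude by \eqref{eq:gamma}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:grid}}]
We use the coordinates of Lemma \ref{lem:two}. Let $\Y$ be the real span of $f_0,\dots,f_4,x_1,x_2,x_3$, which has dimension at most eight. For real $u$ and $b\in\HH$ we have $\re(xb)\in\Y$, and hence by Lemma \ref{lem:eigen}
\begin{equation}\label{eq:Y}
\dist(u,\Y)\le C\,[u-\re(xb)]\le C\,[u-xb].
\end{equation}

\noindent\textbf{Step 1: Bounded functions of a coordinate.}
We claim that for every bounded Lipschitz $G:\R\to\R$ and $j=1,2,3$
\begin{equation}\label{eq:G}
\dist(G(x_j),\Y)\le C\sqrt V\,\big(\|G\|_{L^\infty}+\|G'\|_{L^\infty}\big).
\end{equation}
We may assume that $G$ is smooth. For $j=1,2$ the claim follows from \eqref{eq:lip}, \eqref{eq:Y} and Lemma \ref{lem:two}. For $v=G(x_3)$ we have
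\[
\D v\dA=e_1\,dx_1\wedge dv+e_2\,dx_2\wedge dv .
\]
If $i=1,2$ and $u,\xi$ are smooth real functions, then $T(u,x_i,v)=T(x_i-\xi,v,u)+T(v,u,\xi)$. Thus
\[
|T(u,x_i,v)|\le\big(\|G'\|_{L^\infty}\|x_i-\xi\|+\|G\|_{L^\infty}\|\nabla\xi\|\big)\|\nabla u\| .
\]
Taking the optimal $\xi$ and using Lemma \ref{lem:two}, we see that $\|\D v\|_{-1}$ is bounded by the right side of \eqref{eq:G}. The claim now follows from Lemma \ref{lem:dual} and \eqref{eq:Y}.

\medskip
\noindent\textbf{Step 2: Removing the bound on $G$.}
Fix $j$. By \eqref{eq:G} and Lemma \ref{lem:tent} with $L=1$, there is a set $Z'\subset\R$ of at most nine points such that $K=\{t:\dist(t,Z')\le1\}$ satisfies
\[
\mathcal H^2(\{x\in\Sigma:x_j\notin K\})\le CV .
\]
Given any $1$-Lipschitz $G$, let $G_1(t)=\int_0^tG'\chi_K\,ds$ and $G_2=G-G_1$. Then $|G_1|\le18$, so that \eqref{eq:G} applies to $G_1$, while
\[
[G_2(x_j)]\le\|\nabla G_2(x_j)\|\le C\sqrt V .
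\]
By \eqref{eq:Y} we obtain $\dist(G(x_j),\Y)\le C\sqrt V$. Lemma \ref{lem:tent} with $L=\infty$ now gives a set $Z_j$ of at most nine points with $\int_\Sigma d_j(x_j)^2\dA\le CV$. We sum over $j$.
\end{proof}

\section{Estimates for small pressure}

In this section we treat the range of $\lambda$ in which Proposition \ref{prop:grid} is too weak.

\begin{proposition}\label{prop:small}
There is an absolute constant $c_0>0$ with the following property. If $(\Omega,\lambda)$ is admissible, $\lambda^3V\le c_0$ and $\int_\Sigma x\dA=0$, then
\begin{equation}\label{eq:round}
P\int_\Sigma|x|^2\dA\le18\,V^2 .
\end{equation}
If $\lambda=0$, then $\Omega$ is a ball.
\end{proposition}

We first show that the pressure term in $S$ is negligible. This requires an argument, since at this stage neither the area nor the diameter of $\Sigma$ is under control.

\begin{lemma}\label{lem:negl}
If $(\Omega,\lambda)$ is admissible, then for all smooth $q$
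\[
\lambda\,|\la q,\D q\ra|\le C(\lambda^3V)^{1/4}\|\nabla q\|^2 .
\]
\end{lemma}

\begin{proof}
There is nothing to prove if $\lambda=0$, so by scaling we may assume that $\lambda=1$. Since $\D q\dA=dx\wedge dq$, the quantity $\la q,\D q\ra$ is a sum of terms $\pm T(x_j,u,v)$, where $u$ and $v$ are components of $q$. Let $Z$ be the grid of Proposition \ref{prop:grid}. For $\delta>0$ set
\[
G_1(t)=\int_0^t\chi_{\{d_j\le\delta\}}\,ds,\qquad G_2(t)=t-G_1(t).
\]
Then $|G_1|\le18\delta$, and $\|\nabla G_2(x_j)\|^2\le CV\delta^{-2}$ by Chebyshev's inequality. We estimate the contribution of $G_1$ pointwise and that of $G_2$ by Lemma \ref{lem:wente}, and find
\[
|T(x_j,u,v)|\le C\big(\delta+\delta^{-1}\sqrt V\big)\|\nabla q\|^2 .
\]
It remains to choose $\delta=V^{1/4}$.
\end{proof}

By \eqref{eq:para}, for $\lambda=0$ the stability inequality reads as $\|q_-\|^2\le3\|\D q\|^2$. The next lemma shows that only the sphere achieves the constant $3$, and that this rigidity is quantitative.

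\begin{lemma}\label{lem:rigid}
There is an absolute constant $\e_0\in(0,1)$ with the following property. Let $(\Omega,\lambda)$ be admissible with $\int_\Sigma x\dA=0$, let $0\le\e\le\e_0$, and assume that
\begin{equation}\label{eq:korn}
\|q_-\|^2\le(3+\e)\|\D q\|^2\qquad\text{for all }q\in\A .
\end{equation}
Then \eqref{eq:round} holds. If $\e=0$, then $\Omega$ is a ball.
\end{lemma}

\begin{proof}
In this proof, norms and scalar products refer to the probability measure $P^{-1}\mathcal H^2$ on $\Sigma$, and $O(\sqrt\e)$ denotes a function of norm at most $C\sqrt\e$. We dilate $\Omega$ so that $\|x\|=1$ and choose the axes so that $\la x_i,x_j\ra=\sigma_i\delta_{ij}$. Then $\sum\sigma_i=1$ and $0<\sigma_i<1$. We write $\kappa=3+\e$ and $h=x\cdot\nu$.

The spaces $\HH$ and $x\HH$ are orthogonal. The projection of a function $\psi$ onto $x\HH$ is $xb$, where $b$ is the mean value of $\bar x\psi$. Let $\Pi$ be the projection onto the orthogonal complement of $\HH+x\HH$.

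\medskip
\noindent\textbf{Step 1: The dual inequality.}
Given a smooth $p$, let $q\in\A$ solve $\D q=\Pi p_+$, as in Lemma \ref{lem:solve}. By \eqref{eq:null} we have $\la p_-,\nu q_-\ra=-\|\Pi p_+\|^2$. Expanding the square and using \eqref{eq:korn}, we obtain
\begin{equation}\label{eq:star}
\|\nu q_-+\kappa p_-\|^2\le\kappa\big(\kappa\|p_-\|^2-\|\Pi p_+\|^2\big).
\end{equation}

\medskip
\noindent\textbf{Step 2: The position vector is almost normal.}
Fix $i$ and take the conformal vector field $p=x_ix-\frac12|x|^2e_i$. Set
\[
w=e_i\times x,\qquad w_a=w\cdot\tau_a,\qquad n=w\cdot\nu,\qquad\varphi=-2x_i+w .
\]
Then $\pa_ap=x_i\tau_a+w\times\tau_a$, and so $\tau_a\pa_ap=-x_i+w-w_a\tau_a$ for $a=1,2$. Hence
\[
p_+=\varphi+n\nu,\qquad p_-=w_2\tau_2-w_1\tau_1,\qquad\|p_-\|^2=1-\sigma_i-\|n\|^2 .
\]
The function $\varphi$ has mean zero, and $\bar x\varphi=3x_ix-|x|^2e_i$ has mean $(3\sigma_i-1)e_i$. Since $xe_i=-x_i-w$, we get
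\begin{equation}\label{eq:Pi}
\Pi\varphi=\varphi-(3\sigma_i-1)xe_i=3(\sigma_i-1)x_i+3\sigma_iw .
\end{equation}
Therefore $\|\Pi\varphi\|^2=9\sigma_i(1-\sigma_i)$ and $\la\Pi\varphi,n\nu\ra=3\sigma_i\|n\|^2\ge0$. It follows that $\|\Pi p_+\|^2\ge9\sigma_i(1-\sigma_i)$, and \eqref{eq:star} becomes
\begin{equation}\label{eq:star2}
\|\nu q_-+\kappa p_-\|^2+\kappa^2\|n\|^2\le\kappa(\kappa-9\sigma_i)(1-\sigma_i).
\end{equation}
In particular $\sigma_i\le\frac13+\frac\e9$ for every $i$. As the $\sigma_i$ add up to one, also $\sigma_i\ge\frac13-\frac{2\e}9$. The right side of \eqref{eq:star2} is thus at most $C\e$. Since $n=e_i\cdot(x\times\nu)$ and $i$ is arbitrary, we conclude that
\begin{equation}\label{eq:normal}
x=h\nu+O(\sqrt\e).
\end{equation}

\medskip
\noindent\textbf{Step 3: The function $h$ is almost constant.}
Estimate \eqref{eq:normal} alone would still allow a thin spherical shell, on which $h$ changes sign. To exclude this we use the function $q$ associated with the field $p$ of Step 2. By \eqref{eq:Pi} and \eqref{eq:star2},
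\[
q_+=\nu\,\Pi p_+=\nu\varphi+O(\sqrt\e),\qquad q_-=3\nu p_-+O(\sqrt\e).
\]
Consequently
\begin{align*}
\pa_1q&=-\tfrac12\tau_1(q_++q_-)=\tfrac12\tau_2(\varphi+3p_-)+O(\sqrt\e),\\
\pa_2q&=-\tfrac12\tau_2(q_+-q_-)=-\tfrac12\tau_1(\varphi-3p_-)+O(\sqrt\e).
\end{align*}
The real parts of the main terms are $-2w_2$ and $2w_1$. Hence, by \eqref{eq:normal}, the function $z_i=\frac12\re q$ satisfies
\[
\nabla z_i=\nu\times w+O(\sqrt\e)=he_i-\nu_ix+O(\sqrt\e)=h\nabla x_i+O(\sqrt\e).
\]
We do this for each $i$ and set $z=\sum_iz_ie_i$. Then $\pa_az=h\tau_a+O(\sqrt\e)$, so that
\[
z_+=-2h+O(\sqrt\e),\qquad z_-=O(\sqrt\e).
\]
Now \eqref{eq:star} with $p=z$ gives $\|\Pi h\|\le C\sqrt\e$.

We have $\Pi h=h-h_0-xb$, where $h_0=3V/P$ is the mean of $h$ and $b\in\R^3$ is the mean of $\bar xh$. The imaginary part of $\Pi h$ is $-x\times b$, and
\[
\|x\times b\|^2=\sum_i(1-\sigma_i)b_i^2\ge\tfrac12|b|^2 .
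\]
Thus $|b|\le C\sqrt\e$ and $h=h_0+O(\sqrt\e)$. By \eqref{eq:normal} we arrive at
\[
\|x-h_0\nu\|\le C\sqrt\e .
\]
For $\e_0$ small this implies $h_0^2\ge\frac12\|x\|^2$, which is \eqref{eq:round}. If $\e=0$, then $|x|=h_0$ on $\Sigma$ and $\Omega$ is a ball.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:small}}]
By Lemma \ref{lem:negl}, every $q\in\A$ satisfies
\[
\big(1-C(\lambda^3V)^{1/4}\big)\|\nabla q\|^2\le2\|\D q\|^2 .
\]
If $c_0$ is small, this and \eqref{eq:para} give \eqref{eq:korn} with $\e=C(\lambda^3V)^{1/4}\le\e_0$. We conclude by Lemma \ref{lem:rigid}.
\end{proof}

\section{Proof of the Main Theorem}

We now combine the geometric estimates of Sections 4 and 5 with the balance of forces \eqref{eq:first}.

\begin{proof}[\textbf{Proof of the Main Theorem}]
Let $\Omega$ be a stable equilibrium. By \eqref{eq:YL} and Proposition \ref{prop:key} the pair $(\Omega,\lambda)$ is admissible. By Lemma \ref{lem:solve}, $\Sigma$ is connected and $H\ge\lambda\ge0$.

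\medskip
\noindent\textbf{Step 1: The pressure and the second moment.}
We first show that every grid $Z$ satisfies
\begin{equation}\label{eq:lower}
\int_\Sigma\dist(x,Z)^2\dA\ge c\,V^{4/3}.
\end{equation}
Let $\zeta=\min\{1,\delta^{-2}\dist(\cdot,Z)^2\}$. This function equals one outside at most $9^3$ balls of radius $\delta$, and its Lipschitz constant is at most $2/\delta$. The Sobolev inequality in $BV(\R^3)$, applied to $\zeta\chi_\Omega$, gives
\[
(V-C\delta^3)_+^{2/3}\le C\delta^{-2}\int_\Sigma\dist(x,Z)^2\dA+C\delta^2 .
\]
Choosing $\delta$ to be a small multiple of $V^{1/3}$ we obtain \eqref{eq:lower}. Comparing it with Proposition \ref{prop:grid}, we find
\begin{equation}\label{eq:lambda}
\lambda\le CV^{-1/3}.
\end{equation}

Moreover, there is a grid $Z$ for which \eqref{eq:intro2} holds. If $\lambda^3V>c_0$, this follows from Proposition \ref{prop:grid}. Otherwise we let $Z$ consist of the barycenter of $\Sigma$, and use Proposition \ref{prop:small} and the isoperimetric inequality $P\ge cV^{2/3}$.

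Constant fields $X$ in \eqref{eq:first} show that $QE=0$, so there are two cases to consider. In both we use the identity
\begin{equation}\label{eq:virial}
2P=I+\int E\cdot x\,d\mu+3\lambda V,
\end{equation}
which is \eqref{eq:first} for $X=x$.

\medskip
\noindent\textbf{Step 2: The Taylor limit.}
Let $Q=0$. Integrating the constant $U-E\cdot x$ against $\mu$, we get $\int E\cdot x\,d\mu=2I$. Since the gradient of $U$ equals $E$ in $\Omega$, we also have $2I\ge|E|^2V$. Identity \eqref{eq:virial} now reads as $2P=3I+3\lambda V$.

Let $A_1,\dots,A_5$ be an orthonormal basis of the traceless symmetric $3\times3$ matrices. For every unit vector $\omega$,
\[
\sum_k|A_k\omega|^2=\frac53,\qquad\sum_k(\omega\cdot A_k\omega)^2=\frac23 .
\]
For $X=A_kx$ we have $W'[X]=0$ and $W''[X]=-V$. The cofactor matrix of $A_k$ is $A_k^2-\frac12\mathrm{Id}$, so the surface integrand of $F''[X]$ in \eqref{eq:second} equals $3|A_k\nu|^2-(\nu\cdot A_k\nu)^2-1$. Summing the inequality of Lemma \ref{lem:var} over $k$ gives
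\[
0\le-\frac23P+\frac13I+5\lambda V=4\lambda V-\frac23I .
\]
Therefore
\begin{equation}\label{eq:taylor}
|E|^2\le12\lambda\qquad\text{and}\qquad2P\le21\lambda V,
\end{equation}
and the required bounds follow from \eqref{eq:lambda}.

\medskip
\noindent\textbf{Step 3: The Rayleigh limit.}
Let $E=0$. We may assume that $Q\ge0$, so that $\mu\ge0$. We test \eqref{eq:first} with a monotone field of quadratic growth, in the spirit of Lieb's bound on the ionization of atoms \cite{Lieb}. Let $Z$ be the grid from \eqref{eq:intro2} and set
\[
X(x)=\sum_{j=1}^3\Big(\int_0^{x_j}d_j(s)\,ds\Big)e_j .
\]
Since $Z_j$ has at most nine points, $d_j\ge r/36$ on at least half of any interval of length $r$. Hence
\[
\delta X\cdot(x-y)\ge\frac1{72}\sum_j|x_j-y_j|^3\ge c\,|x-y|^3 .
\]
Furthermore, $\lambda\Div X\ge0$ and $\Div_\Sigma X\le\sqrt3\dist(x,Z)$. Thus \eqref{eq:first} and \eqref{eq:intro2} yield
\begin{equation}\label{eq:charge}
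Q^2\le C\int_\Sigma\dist(x,Z)\dA\le C\,P^{1/2}V^{2/3}.
\end{equation}
On the other hand, the uniformly distributed charge is a competitor in \eqref{eq:energy}, and $\int_\Omega|x-y|^{-1}dy\le CV^{2/3}$ for all $x$. So $I\le CQ^2V^{-1/3}$. By \eqref{eq:virial}, \eqref{eq:lambda} and \eqref{eq:charge},
\[
2P\le CQ^2V^{-1/3}+CV^{2/3}\le CP^{1/2}V^{1/3}+CV^{2/3}.
\]
This gives $P\le CV^{2/3}$, and then \eqref{eq:charge} gives $Q^2\le CV$.

\medskip
\noindent\textbf{Step 4: Zero pressure.}
If $\lambda=0$, then $\Omega$ is a ball of some radius $R$ by Proposition \ref{prop:small}. The second inequality in \eqref{eq:taylor} excludes $Q=0$, and hence $E=0$. Identity \eqref{eq:virial} becomes $8\pi R^2=Q^2/(8\pi R)$, that is, $Q^2=48\pi V$.
\end{proof}

\end{document}
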